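\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Up}{Up}
\newcommand{\N}{\mathbb{N}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\nx}{\rightsquigarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Local finiteness of Heyting algebras]{Closure algebras generated by
open sets and the undecidability of local finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finitely many open subsets of a space generate a finite closure algebra iff
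they generate a finite Heyting algebra. This paper shows that no algorithm
recognises the identities which force finiteness. More precisely, local
finiteness of finitely based varieties of Heyting algebras, or equivalently
local tabularity of finitely axiomatised intermediate logics, is a
$\Pi^0_2$-complete property. This answers a question of Maksimova. Finiteness
of the free algebra on two generators is already undecidable, and the examples
can be realised by pairs of open subsets of the Cantor set. We also answer a
question of Apps by exhibiting two open subsets of the Cantor set whose
partition has no complete semi-trim refinement.
\end{abstract}

\maketitle

\section{Introduction}

The open subsets of a topological space form a Heyting algebra, and McKinsey
and Tarski~\cite{MT} showed that Heyting algebras correspond to closure
algebras generated by their open elements. Rieger~\cite{Rieger} and
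Nishimura~\cite{Nishimura} found that the free Heyting algebra on one generator
is infinite, and described it. Apps~\cite[\S7]{Apps} used this description to
classify the partitions of a space which arise from one open set. He realised
them in the Cantor set, and asked whether several open sets still give rise to
a well-behaved partition.

The most basic question about several open sets is whether they generate a
finite algebra. A variety is \emph{locally finite} if all its finitely
generated members are finite. For a variety of Heyting algebras, this says that
the corresponding intermediate logic is \emph{locally tabular}. For varieties
of closure algebras, where the generators need not be open,
Segerberg~\cite{Segerberg} and Maksimova~\cite{Maksimova} showed that local
finiteness is equivalent to finite depth, and this can be decided from a finite
set of defining identities (see~\cite{CZ}).

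Whether local finiteness can also be decided for Heyting algebras is a
long-standing question, usually attributed to Maksimova;
see~\cite{CZ,BG,MM}. Several results have shown that the situation is more
complicated. Mardaev~\cite{Mardaev} found continuum many varieties of Heyting
algebras which are minimal subject to not being locally finite. Bezhanishvili
and Grigolia~\cite{BG} asked whether it is enough to test the algebras with two
generators, and Hyttinen, Martins, Moraschini and Quadrellaro~\cite{HMMQ}
showed that no fixed number of generators is enough. In the positive direction,
Martins and Moraschini~\cite{MM} gave an algorithm for the bi-Heyting algebras
arising from trees and co-trees. We know of no earlier solution of the general
problem.

This paper shows that the problem is undecidable, and finds its exact
complexity. Computations were first encoded in intermediate logics by
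Shehtman~\cite{Shehtman}, and Chagrov and Zakharyaschev~\cite{CZ93} used such
encodings to prove that many other properties of these logics are undecidable.
The particular difficulty with local finiteness is that, when the computations
stop, we have to control \emph{every} finitely generated algebra satisfying the
identities, including those that look nothing like the intended ones.

We deal with this by means of \emph{pedigrees}. In an infinite finitely
generated algebra, certain elements are produced from two ``parents'' by one of
three fixed operations, and the parents have parents in their turn. We
construct posets, the \emph{linked ladders}, in which the possible parents of
an element are so restricted that every deep pedigree displays a step of a
computation. This property can be expressed by an identity, and it is then
inherited by the whole variety.

We write $\V(\varepsilon)$ for the variety of Heyting algebras defined by an
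identity $\varepsilon$; finitely many identities can always be combined into
one. Pedigrees are defined in Section~\ref{sec:def} and linked ladders in
Section~\ref{sec:ladders}. In Sections~\ref{sec:variety} and~\ref{sec:converse}
we attach a variety to any finite rule for sequences, and prove:

\medskip\noindent\textbf{Representation (Theorem~\ref{thm:rep}).}
From a subset $\Omega$ of $\{1,\ldots,K\}^4$ we can compute an identity
$\varepsilon_\Omega$ such that $\V(\varepsilon_\Omega)$ fails to be locally
finite iff some sequence $(c_j)$ satisfies
$(c_j,c_{2j+1},c_{2j+2},c_{2j+3})\in\Omega$ for all large $j$.

\medskip
In Section~\ref{sec:undec} we simulate Turing machines by rules and deduce:

\medskip\noindent\textbf{Undecidability (Theorem~\ref{thm:main}).}
\begin{enumerate}
\item[(i)] The set of identities $\varepsilon$ such that $\V(\varepsilon)$ is
locally finite is $\Pi^0_2$-complete.
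\item[(ii)] The set of identities $\varepsilon$ such that the free algebra of
$\V(\varepsilon)$ on $n$ generators is finite is $\Sigma^0_1$-complete for each
$n\ge2$, and is decidable for $n=1$.
\end{enumerate}

\medskip
Thus neither local finiteness nor its failure has a finite certificate in
general. In Section~\ref{sec:cantor} we return to Stone spaces and obtain:

\medskip\noindent\textbf{Two open sets (Theorems~\ref{thm:cantor}
and~\ref{thm:notrim}).}
It is undecidable whether a given identity forces two open subsets of the
Cantor set to generate a finite closure algebra. There are two open subsets of
the Cantor set whose partition is not refined by any complete semi-trim
partition.

\subsection{Background: finite closure algebras and $\omega$-categorical
structures}

If $H$ is a Heyting subalgebra of the open sets of a space, then the Boolean
combinations of members of $H$ form a closure algebra~\cite{MT}. So a family of
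open sets generates a finite closure algebra iff it generates a finite Heyting
algebra. In that case the atoms of the closure algebra form a partition indexed
by a finite poset, in the sense of~\cite{Apps}.

The open subsets of the Stone space of a countable Boolean algebra $R$
correspond to the ideals of $R$. In their work on $\omega$-categorical rings,
Macintyre and Rosenstein~\cite{MR} proved that a system $(R,J_1,\ldots,J_n)$
with distinguished ideals is $\omega$-categorical iff the $J_i$ generate a
finite Heyting algebra and $R/J$ has finitely many atoms for each $J$ in that
algebra. Our results therefore also say that the laws which guarantee the first
of these conditions cannot be recognised effectively.

\subsection{Notation}

We write $\N=\{0,1,2,\ldots\}$, and ``almost all'' means all but finitely many.

Let $G$ be a poset. Its upper subsets form a Heyting algebra $\Up(G)$, in which
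$V\to U$ is the set of points lying below (or equal to) no point of $V-U$. For
$y\in G$ we put
\[
D(y)=\{x\mid x>y\},\qquad {\uparrow}y=D(y)\cup\{y\},\qquad
C(y)=\{x\mid x\not<y\}.
\]
These are upper sets, and $y\in C(y)$. We note that $C(y)$ contains every upper
set which omits $y$, and that $C(y)\subsetneq C(x)$ if $x<y$. We say that $G$
is \emph{directed} if any two points have a common lower bound.

\section{Forks and pedigrees: definitions, an example and basic properties}
\label{sec:def}

\begin{defn}
We will use the following terms in the language of Heyting algebras:
\begin{gather*}
\delta(u,v)=v\vee(v\to u),\qquad
\kappa(u,v)=\delta(v,\delta(u,v)),\qquad
\sigma(u,v)=\delta(u,v)\vee\delta(v,u),\\
\lambda_0(u,v)=u\wedge v,\qquad \lambda_1(u,v)=u\vee v,\qquad
\lambda_{k+1}=\delta(\lambda_{k-1},\lambda_k)\quad(k\ge1),\\
\theta(u_1,\ldots,u_8)=(\kappa(u_1,u_2)\wedge\kappa(u_3,u_4))\vee
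(\kappa(u_5,u_6)\wedge\kappa(u_7,u_8)).
\end{gather*}
The terms $\sigma$ and $\lambda_k$ are symmetric, so we may apply them to
unordered pairs. The values of $\theta$ in an algebra include the values of
$\kappa$, and the meet and join of any two values of $\kappa$.
\end{defn}

\begin{lem}\label{lem:delta}
Let $U,V\in\Up(G)$. Then, with the empty intersection equal to $G$,
\begin{equation}\label{eq:delta}
\delta(U,V)=V\cup\bigcap_{x\in V-U}C(x).
\end{equation}
In particular $\sigma(U,V)=G$ if $U$ and $V$ are comparable. Moreover
$\kappa(U,V)$ is the union of two intersections of sets of the form $C(x)$.
\end{lem}

\begin{proof}
A point outside $V$ belongs to $V\to U$ iff it is not strictly below any point
of $V-U$, which gives~\eqref{eq:delta}. Write $\delta(U,V)=V\cup E_1$
accordingly. Then $\kappa(U,V)=V\cup E_1\cup E_2$, where $E_2$ is the
intersection of the $C(x)$ for $x\in E_1-V$. As $V\subseteq E_2$, we have
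$\kappa(U,V)=E_1\cup E_2$.
\end{proof}

\begin{example}\label{ex:ladder}
The \emph{Rieger--Nishimura ladder} is the poset $L=\{p_0,p_1,\ldots\}$ with
$p_s<p_t$ iff $s\ge t+2$. The algebra $\Up(L)$ is freely generated by
$\{p_0\}$, and all its proper quotients are finite. If
$B_t=\{p_0,\ldots,p_t\}$, then $\delta(B_{t-1},B_t)=C(p_t)=B_{t+1}$. So
repeated use of $\delta$ takes us down the ladder one point at a time.
\end{example}

\begin{defn}
A \emph{fork} is an unordered pair $f=\{U,V\}$ of upper sets which are
incomparable under inclusion. Its \emph{sides} are $U$ and $V$, and we write
$f^-=U\cap V$ and $f^+=U\cup V$.

An ordered pair $(U,V)$ of upper sets is a pair of \emph{parents} of $R$ if
either
\begin{enumerate}
\item[(a)] $R=\delta(U,V)$, where $V\not\subseteq U$ and $R\not\subseteq V$; or
\item[(b)] $\{U,V\}$ is a fork, and $R=U\cap V$ or $R=U\cup V$.
\end{enumerate}

A \emph{pedigree of depth $d$} is a full binary tree of upper sets, its
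\emph{nodes}, with the root at level $0$ and the leaves at level $d$, in which
the two successors of each node other than a leaf are a pair of parents for it.
Each such node is labelled by the operation $\delta$, $\cap$ or $\cup$ used to
produce it. A \emph{candidate} of the pedigree is any pair
\[
\{Z,\ \delta(Y,\delta(X,Y))\},\qquad\text{where $X,Y,Z$ are nodes.}
\]
\end{defn}

\begin{defn}
A \emph{clause} is a finite disjunction of inequalities $s_i\le t_i$ between
terms. It is \emph{$\theta$-true} in a Heyting algebra if it holds whenever its
variables are given values of $\theta$ in that algebra. Its \emph{associated
identity} is obtained from $\bigvee_i(s_i\to t_i)=1$ by substituting for each
variable a copy of $\theta$ in eight new variables.
\end{defn}

\begin{lem}\label{lem:transfer}
If a clause is $\theta$-true in an algebra, then the algebra satisfies the
associated identity. The converse holds for $\Up(G)$ if $G$ is non-empty and
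directed.
\end{lem}

\begin{proof}
We have $s\le t$ iff $s\to t=1$. In a directed poset, a union of finitely many
proper upper subsets is proper.
\end{proof}

\begin{rem}\label{rem:clauses}
Suppose that the hypothesis of an implication is built from non-inclusions
between terms, and its conclusion from inclusions, using only ``and'' and
``or''; we allow the conclusion to be the empty disjunction. Then the
implication can be rewritten effectively as a finite set of clauses. In a
pedigree with given labels, each node is a term in the leaves, and the
statement that we have a pedigree is a conjunction of non-inclusions. It may
therefore be used as such a hypothesis.
\end{rem}

\section{Linked ladders}\label{sec:ladders}

Throughout this section we fix $K\ge1$ and a sequence $c=(c_j)_{j\ge0}$ in
$\{1,\ldots,K\}$. We will join finite ladders end to end, with the length of
the $j$th recording $c_j$. To get from one ladder to the next will require a
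point left behind at a much earlier junction.

\begin{defn}
Let $n_0=-1$ and $n_{j+1}=n_j+10c_j+1$. Put
\[
B_t=\{x\in\N\mid x\le t\}\quad(t\ge-1),\qquad
S_j=B_{n_j}\cup\{n_j+2\}\quad(j\ge1).
\]
Define $C(y)$ for each $y\in\N$ by
\begin{equation}\label{eq:C}
\begin{aligned}
C(n_j-1)&=B_{n_j+1} &&(j\ge1),\\
C(n_j)&=S_{2j} &&(j\ge1),\\
C(n_j+1)&=S_{2j+1} &&(j\ge0),\\
C(t)&=B_{t+1} &&(j\ge0,\ n_j+2\le t\le n_{j+1}-2).
\end{aligned}
\end{equation}
The \emph{linked ladder} $F=F(c)$ is the set $\N$ with the strict order
$x\prec y$ iff $x\notin C(y)$. The \emph{cuts of $F$} are the sets $B_t$, the
sets $S_j$, and $\N$.
\end{defn}

To see that $\prec$ is a strict order, note first that $C(y)\supseteq B_{y+1}$,
so that $x\prec y$ implies $x\ge y+2$. Also, if $y$ lies outside one of the
sets $B_t$ or $S_j$, then so does every integer $x\ge y+2$. This gives
transitivity. The notation $C(y)$ now agrees with that of the introduction, and
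every cut is an upper set.

The only forks of cuts are
\[
f_j=\{B_{n_j+1},S_j\}\quad(j\ge1),\qquad\text{with}\quad
f_j^-=B_{n_j},\quad f_j^+=B_{n_j+2}.
\]
Hence the cuts are closed under finite unions and arbitrary intersections. By
Lemma~\ref{lem:delta} they are closed under $\delta$, and \emph{every value of
$\theta$ in $\Up(F)$ is a cut}.

\begin{lem}\label{lem:table}
Suppose that $U$ and $V$ are cuts, $V\not\subseteq U$ and
$R=\delta(U,V)\not\subseteq V$. Then for some $j\ge0$, writing $n=n_j$, we are
in one of the following cases.
\[
\begin{array}{c|l|l|l}
 & V & U & R\\ \hline
1 & B_t\quad(n+4\le t\le n_{j+1}-2) & B_{t-1} & B_{t+1}\\
2 & B_{n+3} & B_{n+2}\text{ or }S_j & B_{n+4}\\
3 & B_{n+2}\text{ or }S_j & B_{n-1},\ B_n\text{ or }B_{n+1} & B_{n+3}\\
4 & S_j & B_{n-2} & B_{n+2}\\
5 & B_{n-1}\text{ or }B_n & B_{n-2} & B_{n+1}\\
6 & B_n\text{ or }B_{n+1} & B_{n-1} & S_{2j}\\
7 & B_{n+1} & B_n\text{ or }S_j & S_{2j+1}\\
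8 & B_{n+2} & S_j & S_{2j+1}
\end{array}
\]
For $j=0$ the undefined sets $B_{n-2}$, $B_{n-1}$ and $S_0$ are to be omitted.
Conversely, $\delta(U,V)=R$ in each of the cases listed.
\end{lem}

\begin{proof}
The cut $V$ is finite and non-empty. By~\eqref{eq:delta}, $U$ contains every
$x\in V$ such that $C(x)\subseteq V$. So by~\eqref{eq:C}:
\begin{itemize}
\item $t-1\in U$ if $V=B_t$ with $n+3\le t\le n_{j+1}-2$;
\item $n-2\in U$ if $j\ge1$ and $V$ is $B_{n-1}$, $B_n$ or $S_j$;
\item $n-1\in U$ if $j\ge1$ and $V$ is $B_{n+1}$ or $B_{n+2}$.
\end{itemize}
As $V\not\subseteq U$, this leaves only the listed pairs. In each case $R$ is
read off from \eqref{eq:delta} and~\eqref{eq:C}.
\end{proof}

\begin{lem}\label{lem:terms}
Let $j\ge1$ and $k\ge1$. Then $\sigma(f_j)=S_{2j+1}$. The cut
$\lambda_{10k}(f_j)$ is a side of $f_{j+1}$ if $k=c_j$, and otherwise is
comparable with every cut.
\end{lem}

\begin{proof}
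The first statement follows from lines 3 and 7 of the table. Write $n=n_j$,
$n'=n_{j+1}$, $m=10c_j$ and $\lambda_i=\lambda_i(f_j)$. Lines 1 to 3 give
$\lambda_i=B_{n+i+1}$ for $1\le i\le m-1$, so that $\lambda_{m-1}=B_{n'-1}$.
Lines 5 and 6 then give $\lambda_m=B_{n'+1}$ and $\lambda_{m+1}=S_{2j+2}$. The
point $n'+2$ lies in $\lambda_{m+1}-\lambda_m$ and has
$C(n'+2)\subseteq\lambda_{m+1}$. Hence $\lambda_{m+2}=\lambda_{m+1}$, and
$\lambda_i=\N$ for $i\ge m+3$.
\end{proof}

\begin{lem}\label{lem:generate}
The subalgebra of $\Up(F)$ generated by $B_0$ and $B_1$ is infinite. For each
$m\ge1$, so is the subalgebra generated by $\{B_t\mid n_m-1\le t<n_{2m}\}$.
\end{lem}

\begin{proof}
Let $j\ge1$. From $B_{n_j-2}$, $B_{n_j-1}$ and $S_j$ we obtain $B_{n_j+1}$ by
line 5, then $f_j^-$ and $f_j^+$, and then all $B_t$ with $n_j\le t<n_{j+1}$ by
lines 1 to 3. By lines 6 and 7,
\[
S_{2i}=\delta(B_{n_i-1},B_{n_i}),\qquad S_{2i+1}=\delta(B_{n_i},B_{n_i+1}).
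\]
The second statement follows by induction on $j\ge2m$. For the first, lines 1
to 3 give all $B_t$ with $t<n_1$ from $B_{-1}=\emptyset$, $B_0$ and $B_1$, and
we use induction on $j\ge1$.
\end{proof}

The next Proposition says that there is essentially no other way of generating
the cuts.

\begin{prop}[Pedigrees]\label{prop:pedigree}
Let $e=10K$, and let $B_t$ be the root of a pedigree of cuts of $F$, where
$n_j\le t<n_{j+1}$.
\begin{enumerate}
\item[(i)] If the depth is at least $e$, then $j\ge1$ and $B_{n_j-2}$ is a node
of level at most $e$. If also $t\ge n_j+2$, then $S_j$ is a node of level at
most $e$.
\item[(ii)] If the depth is at least $2e+1$, then $j\ge2$, $S_{j-1}$ is a node
of level at most $2e$, and $f_{j-1}$ is a candidate.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Write $n=n_j$, so that $t\le n+e$. Besides the parents listed in
Lemma~\ref{lem:table}, we need only allow for the forks $f_i$ as parents of
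$B_{n_i}$ and $B_{n_i+2}$. If $t\ge n+4$, then $B_{t-1}$ is one of the parents
of $B_t$. So in at most $e-3$ steps we reach a node $B_s$ with $s=\min(t,n+3)$.

If $j=0$, then $B_n$, $B_{n+1}$ and $B_{n+2}$ have no parents, and the parents
of $B_{n+3}$ are among them. This contradicts the assumption on the depth. So
$j\ge1$, and in every pedigree:
\begin{itemize}
\item $B_{n-1}$ and $B_{n+1}$ have $B_{n-2}$ as a parent;
\item $B_n$ has $B_{n+1}$ as a parent;
\item the parents of $B_{n+2}$ are $S_j$ and one of $B_{n-2}$, $B_{n+1}$;
\item the parents of $B_{n+3}$ are one of $B_{n+2}$, $S_j$ and one of
$B_{n-1}$, $B_n$, $B_{n+1}$.
\end{itemize}
The required nodes therefore occur within three steps of $B_s$.

(ii) Apply (i) to the root, and then to the node $B_{n_j-2}$. We find that
$j\ge2$, and that $Z=S_{j-1}$ and $Y=B_{n_{j-1}-2}$ are nodes of level at most
$2e$. One parent of $Y$ is $X=B_{n_{j-1}-3}$. Lines 1 and 5 give
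$\delta(Y,\delta(X,Y))=B_{n_{j-1}+1}$, as required.
\end{proof}

\section{The variety of a rule}\label{sec:variety}

\begin{defn}
A \emph{rule} is a subset $\Omega$ of $\{1,\ldots,K\}^4$, for some $K\ge1$. A
sequence $c$ in $\{1,\ldots,K\}$ \emph{obeys $\Omega$ from $m$} if
$(c_j,c_{2j+1},c_{2j+2},c_{2j+3})\in\Omega$ for all $j\ge m$. It
\emph{eventually obeys} $\Omega$ if it obeys $\Omega$ from some $m\ge1$.

For $1\le k\le K$, we write $f\nx_k g$ if $f$ and $g$ are forks and
$\lambda_{10k}(f)$ is incomparable with a side of $g$. We write $f\nx g$ if
this holds for some such $k$. Let $d=40K+2$, and consider the following
conditions.
\begin{description}
\item[A1] If $f$ is a fork, then every $R$ satisfies $R\subseteq f^-$ or
$R\supseteq f^+$, or equals a side of $f$.
\item[A2] Every pedigree of depth $d$ has a candidate $f$ and a node $T$ such
that $\sigma(f)\subseteq T$.
\item[A3] Suppose that the root of a pedigree of depth $d$ is labelled $\cap$,
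and let $g$ be the fork formed by its parents. Then there is a candidate $f$
such that $\sigma(f)\subseteq\sigma(g)$ and $\lambda_{10k}(f)$ equals a side of
$g$ for some $k\in\{1,\ldots,K\}$.
\item[A4] Suppose that $f\nx g$, that $h$ is a fork, and that $R$ is either a
side of $h$ or $\sigma(h)$. Then $R\subseteq f^-$ or $R\supseteq g^+$, or $R$
equals a side of $f$ or of $g$.
\item[A5] Suppose that $f\nx_k f'$ and $g\nx_l g'\nx_m g''\nx_r g'''$, and that
$\sigma(f)$ is incomparable with a side of $g$. Then $\sigma(f')$ equals a side
of $g''$, and $(k,l,m,r)\in\Omega$.
\end{description}
The variables in A2 and A3 are the leaves of the pedigree. The variables in the
other conditions are the sides of the forks, together with $R$ in A1. We treat
separately each labelling of the pedigree, each choice of the term $R$ in A4,
and each $(k,l,m,r)$ in A5. By Remark~\ref{rem:clauses} we then have a finite
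set of clauses, computable from $K$ and $\Omega$. We let $\varepsilon_\Omega$
be the conjunction of their associated identities.
\end{defn}

\begin{thm}[Representation]\label{thm:rep}
Let $\Omega$ be a rule.
\begin{enumerate}
\item[(i)] If some sequence obeys $\Omega$ from $1$, then
$\V(\varepsilon_\Omega)$ contains an infinite algebra with two generators.
\item[(ii)] If some sequence eventually obeys $\Omega$, then
$\V(\varepsilon_\Omega)$ is not locally finite.
\item[(iii)] If no sequence eventually obeys $\Omega$, then
$\V(\varepsilon_\Omega)$ is locally finite.
\end{enumerate}
\end{thm}

Part (iii) is proved in the next section.

\begin{proof}[Proof of (i) and (ii)]
Let $c$ obey $\Omega$ from $m\ge1$, and let $F=F(c)$. We check the five
conditions when the variables range over cuts of $F$. A1 is clear. By
Lemma~\ref{lem:terms}, $f_j\nx_k g$ iff $k=c_j$ and $g=f_{j+1}$.

For A2, note that $d=4e+2$, where $e=10K$. The root is a finite cut, by
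Lemma~\ref{lem:table}. Either it is some $S_j$, or
Proposition~\ref{prop:pedigree}(ii) applies to it. In both cases there is a
node $T=S_j$ of level at most $2e$. By lines 6 to 8, $T$ has a parent $B_t$
with $n_i\le t\le n_i+2$, where $i=\lfloor j/2\rfloor$. Applying
Proposition~\ref{prop:pedigree}(ii) to this parent, we see that $f_{i-1}$ is a
candidate, and $\sigma(f_{i-1})=S_{2i-1}\subseteq T$.

For A3, if $g=f_j$ then the root is $B_{n_j}$. We take $f=f_{j-1}$, by
Proposition~\ref{prop:pedigree}(ii) and Lemma~\ref{lem:terms}.

For A4, the forks $f$ and $g$ are consecutive, and $R$ is a side of some $f_i$.

For A5, if $f=f_j$ then $f'=f_{j+1}$, $g=f_{2j+1}$ and $g''=f_{2j+3}$. So
$\sigma(f')$ is a side of $g''$. The quadruple concerned is
$(c_j,c_{2j+1},c_{2j+2},c_{2j+3})$, which lies in $\Omega$ provided that
$j\ge m$.

All values of $\theta$ in $\Up(F)$ are cuts. So if $m=1$, then
$\Up(F)\in\V(\varepsilon_\Omega)$ by Lemma~\ref{lem:transfer}, and (i) follows
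from Lemma~\ref{lem:generate}.

For (ii), let $H$ consist of $\emptyset$ and all upper sets containing
$B=B_{n_m-1}$. Every point outside $B$ lies below $1\in B$, so
$U\to\emptyset=\emptyset$ whenever $U\supseteq B$. Since also
$U\to V\supseteq V$, the set $H$ is a subalgebra of $\Up(F)$. The forks of cuts
lying in $H$ are the $f_j$ with $j\ge m$. Hence A1 to A5 are $\theta$-true in
$H$, and $H\in\V(\varepsilon_\Omega)$. By Lemma~\ref{lem:generate}, $H$ has an
infinite finitely generated subalgebra.
\end{proof}

\section{Infinite finitely generated algebras}\label{sec:converse}

\subsection{Reduction to a poset}

The first Proposition holds in every variety of Heyting algebras. It is a
variant of the usual analysis of finitely generated algebras by colours and
reductions, due to de Jongh and Troelstra~\cite{JT} and Esakia and
Grigolia~\cite{EG}; we include the proof.

\begin{prop}\label{prop:poset}
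Let $\V$ be a variety of Heyting algebras which is not locally finite. Then
there are an infinite directed poset $G$ and a cofinite lower subset $G_0$ of
$G$ such that $\Up(G)\in\V$, each ${\uparrow}x$ is finite, and:
\begin{description}
\item[G1] if $w,x\in G_0$ and $D(w)=D(x)$, then $w=x$;
\item[G2] if $x\in G_0$, then there is no $w$ with $D(w)={\uparrow}x$;
\item[G3] every infinite upper subset of $G$ contains an infinite descending
chain.
\end{description}
\end{prop}

\begin{proof}
Let $H\in\V$ be infinite, with a finite generating set. Order the prime filters
of $H$ by inclusion, and let the \emph{colour} of a prime filter be the set of
generators it contains. We recall that $a\to b$ belongs to a prime filter $x$
iff every prime filter $y\ge x$ containing $a$ also contains $b$. We claim:
\begin{itemize}
\item[$(*)$] if $Y$ is a set of prime filters of the same colour, and
${\uparrow}y-Y$ is the same for all $y\in Y$, then $|Y|\le1$.
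\end{itemize}
Indeed, the elements of $H$ which belong to all members of $Y$ or to none form
a subalgebra, by the description of $\to$ just given. This subalgebra contains
the generators, so it is $H$.

Let $X$ be the set of prime filters $x$ such that ${\uparrow}x$ is finite.
Suppose that $X$ is finite. As $H$ is infinite, there is a prime filter
$w\notin X$. Choose one of maximal colour, and subject to this with
$X\cap{\uparrow}w$ minimal. Then $(*)$ applies to $Y={\uparrow}w-X$, so
${\uparrow}w$ is finite, a contradiction. Hence $X$ is infinite.

By $(*)$ applied to $\{w,x\}$, distinct points $w,x$ of the same colour satisfy
neither $D(w)=D(x)$ nor $D(w)={\uparrow}x$. Let the depth of $x\in X$ be the
size of the longest chain in ${\uparrow}x$. By induction there are finitely
many points of each depth, and each point of depth $k+1\ge2$ lies below a point
of depth $k$. By K\"onig's Lemma, every infinite upper subset of $X$ contains
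an infinite descending chain.

The colours along such a chain decrease, and so are eventually constant. Choose
a chain $z_0>z_1>\cdots$ in $X$ of constant colour $\gamma$, with $\gamma$
maximal. Let $G=\bigcup_i{\uparrow}z_i$, and let $G_0$ be the set of its points
of colour $\gamma$. The set $G-G_0$ is an upper set whose points have colours
strictly containing $\gamma$. It therefore has no infinite descending chain,
and is finite. This proves G1 to G3.

Finally, for $x\in G$ the map $a\mapsto\{y\ge x\mid a\in y\}$ is a homomorphism
from $H$ to $\Up({\uparrow}x)$. It is surjective, since ${\uparrow}x$ is finite
and whenever $y\not\le y'$ some element of $H$ lies in $y-y'$. As $\Up(G)$
embeds in the product of the algebras $\Up({\uparrow}x)$, it belongs to $\V$.
\end{proof}

For the rest of this section we suppose that $\V(\varepsilon_\Omega)$ is not
locally finite, and fix $G$ and $G_0$ as in the Proposition. By
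Lemma~\ref{lem:transfer}, conditions A1 to A5 are $\theta$-true in $\Up(G)$. We
note from A1 that each value of $\theta$ is incomparable with at most one
other.

\subsection{Existence of parents}

\begin{lem}\label{lem:Cx}
For $x\in G_0$, the set $C(x)$ is a value of $\kappa$. For all $x\in G$, the
set $C(x)$ is finite.
\end{lem}

\begin{proof}
Let $x\in G_0$, let $N$ be the upper set $C(x)-\{x\}$, and let
$E=\delta(D(x),N)$. By~\eqref{eq:delta}, $E$ consists of $N$ and the points $w$
with $D(w)\cap N\subseteq D(x)$. So $C(x)\subseteq E$. If $E$ contained a point
strictly below $x$, then it would contain a point $w$ covered by $x$. Every
point of $D(w)$ other than $x$ lies in $N$, so we would have
$D(w)={\uparrow}x$, contrary to G2. Hence $E=C(x)$, and
$\kappa(D(x),N)=\delta(N,C(x))=C(x)$.

Suppose that $C(x)$ is infinite. Choose $x'<x$, which is possible as $G$ is
directed and $G\ne{\uparrow}x$. By G3 there is a chain $w_0>w_1>w_2$ in
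$(C(x)\cap G_0)-{\uparrow}x'$. For $i=0,1$ we have $x'\in C(w_i)-C(x)$ and
$w_{i+1}\in C(x)-C(w_i)$. So $C(x)$ is incomparable with the two distinct sets
$C(w_0)$ and $C(w_1)$, contrary to A1. Thus $C(x)$ is finite. Any $y\in G$ lies
above some $x\in G_0$, and then $C(y)\subseteq C(x)$.
\end{proof}

\begin{defn}
Fix $z\in G_0$. A point is \emph{late} if it is strictly below $z$. By
Lemma~\ref{lem:Cx} almost all points are late, and all late points lie in
$G_0$. The \emph{cuts of $G$} are $G$ itself, the sets $C(x)$ with $x$ late,
and the sets $f^-$ and $f^+$ for forks $f$ formed from two such $C(x)$.
\end{defn}

There are infinitely many cuts, all are values of $\theta$, and all but $G$ are
finite. By A1, the sets $f^-$ and $f^+$ are comparable with every cut, so the
cuts form a lattice under $\cap$ and $\cup$. Every cut contains $C(z)$, which
is the set of points that are not late. So by~\eqref{eq:delta} the cuts are
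also closed under $\delta$. From now on, forks and pedigrees will consist of
cuts of $G$.

\begin{prop}[Parents]\label{prop:parents}
Let $\mathscr{E}$ be a finite set of cuts and let $s\ge0$. Then almost every
cut is the root of a pedigree of depth $s$ whose nodes are finite cuts outside
$\mathscr{E}$.
\end{prop}

\begin{proof}
It is enough to choose a pair of finite cuts as parents for almost every cut,
in such a way that no cut is chosen infinitely often. The result then follows
by induction on $s$.

For a cut of the form $f^-$ or $f^+$, we choose the sides of $f$. Each cut is a
side of at most one fork, so it is chosen at most twice in this way.

Choose a late point $z'$ below all the points that are not late, and say that
$x$ is \emph{deep} if $x<z'$. Almost all points are deep. For a deep point $x$,
let
\begin{align*}
V_x&=\{w\mid D(w)\subseteq D(x)\}=\bigcap_{y\notin D(x)}C(y),\\
U_x&=\{w\mid D(w)\subsetneq D(x)\}=V_x\cap\bigcup_{y\in D(x)}C(y).
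\end{align*}
In the intersection, every $y$ is late. In the union, any $y$ which is not late
may be omitted, because $C(y)\subseteq C(z')$ and $z'\in D(x)$. So $U_x$ and
$V_x$ are cuts, and they are contained in $C(x)$. By G1 we have
$V_x-U_x=\{x\}$, and hence $\delta(U_x,V_x)=C(x)$. Thus $(U_x,V_x)$ is a pair
of parents of $C(x)$ provided that $V_x\ne C(x)$. Both cuts contain $D(x)$, so
by G1 a given finite cut equals $U_x$ or $V_x$ for only finitely many $x$.

Now let $R$ be a finite cut which is not of the form $f^-$ or $f^+$. Discarding
finitely many $R$, we may assume that every $x$ with $C(x)=R$ is deep. There is
at least one such $x$, and it remains to find one with $V_x\ne R$.

Suppose that $V_x=R$ for all of them. If $x$ and $x'$ are two such points, then
$x\in V_{x'}$ and $x'\in V_x$, so $x=x'$ by G1. Hence for each
$y\notin{\uparrow}x$ we have $C(y)\supseteq V_x=R$ and $C(y)\ne R$. Let
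\[
R'=\bigcap_{y\notin{\uparrow}x}C(y).
\]
This is an intersection of finitely many cuts, each strictly containing $R$. As
$R$ is not the intersection of two incomparable cuts, there is a point
$w\in R'-R$. Then $w<x$ and $D(w)\subseteq{\uparrow}x$. So $D(w)={\uparrow}x$,
contrary to G2.
\end{proof}

\subsection{Recovering a sequence}

\begin{proof}[Proof of Theorem~\ref{thm:rep}(iii)]
We must find a sequence which eventually obeys $\Omega$. By
Lemmas~\ref{lem:delta} and~\ref{lem:Cx}, a pair $f$ of cuts is a fork iff
$\sigma(f)$ is finite.

\smallskip
\textbf{Step 1.} \emph{There are infinitely many forks.}
Otherwise, by Proposition~\ref{prop:parents} there is a pedigree of depth $d$
whose nodes are finite and are not sides of forks. By A2 it has a candidate $f$
with $\sigma(f)$ finite. So $f$ is a fork, and one of its sides is a node,
which is a contradiction.

By A1, any two distinct forks $f,g$ satisfy $f^+\subseteq g^-$ or
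$g^+\subseteq f^-$. As their sides are finite, we can list the forks as
$g_0,g_1,g_2,\ldots$, with $g_i^+\subseteq g_{i+1}^-$ for all $i$.

\smallskip
\textbf{Step 2.} \emph{We have $g_i\nx g_{i+1}$ for almost all $i$.}
For almost all $i$, both sides of $g_{i+1}$ are roots of pedigrees of depth
$d-1$. Together these give a pedigree of $g_{i+1}^-$. Let $f$ be a candidate as
in A3. Then $\sigma(f)$ is finite, so $f$ is a fork and $f\nx g_{i+1}$. As
$f^+\subseteq\lambda_{10k}(f)$ for all $k\ge1$, we have $f=g_s$ for some
$s\le i$. If $s<i$, then A4 fails when $R$ is a side of $g_i$. So $f=g_i$.

Fix $a$ and $k_a,k_{a+1},\ldots$ such that $g_i\nx_{k_i}g_{i+1}$ for all
$i\ge a$.

\smallskip
\textbf{Step 3.} \emph{The cut $\sigma(g_a)$ is a side of $g_b$ for some
$b>a$.}
The set $\sigma(g_a)$ is finite and contains $g_a^+$. Let $i\ge a$ be the
largest index such that it contains $g_i^+$. In A4, applied to $g_i\nx g_{i+1}$
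and $R=\sigma(g_a)$, the only possibility is that $R$ is a side of $g_{i+1}$.

\smallskip
\textbf{Step 4.} By A5 and induction on $s\ge0$, the cut $\sigma(g_{a+s})$ is a
side of $g_{b+2s}$, and
\[
(k_{a+s},\,k_{b+2s},\,k_{b+2s+1},\,k_{b+2s+2})\in\Omega .
\]
Let $m=b-a-1$, put $c_j=k_{a+j-m}$ for $j\ge m$, and choose the earlier terms
arbitrarily. If $j=m+s$, then $c_j=k_{a+s}$ and $c_{2j+1}=k_{b+2s}$, and so the
displayed quadruple is $(c_j,c_{2j+1},c_{2j+2},c_{2j+3})$. Hence $c$ eventually
obeys $\Omega$.
\end{proof}

\section{Undecidability}\label{sec:undec}

A sequence which only eventually obeys a rule may begin with arbitrary data, so
we cannot prescribe the initial configuration of a machine. We allow for this
by restarting the computation at longer and longer intervals. Our Turing
machines are deterministic, have a one-way infinite tape, and take an input
$m\in\N$ written in unary.

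\begin{prop}\label{prop:machine}
From a Turing machine $M$ we can compute a rule $\Omega(M)$ such that:
\begin{enumerate}
\item[(i)] some sequence eventually obeys $\Omega(M)$ iff $M$ fails to halt on
some input;
\item[(ii)] if $M$ fails to halt on input $0$, then some sequence obeys
$\Omega(M)$ from $1$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} A \emph{snapshot} is a non-empty word $u$ with three tracks.
The input track has the form $1^m0^{|u|-m}$. The clock track has exactly one
marked position. The work track holds a configuration of $M$, with exactly one
position marked by the head and its state. For snapshots $u$ and $u'$, write
$u\vdash u'$ if $|u'|=|u|+1$, they have the same value of $m$, and either
\begin{itemize}
\item the clock mark of $u$ is at position $p>1$, that of $u'$ is at $p-1$, and
the work track of $u'$ comes from that of $u$ by appending a blank and
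performing one step of $M$; or
\item the clock mark of $u$ is at position $1$, that of $u'$ is at the last
position, and the work track of $u'$ is the initial configuration on input $m$.
\end{itemize}
No step can be performed from a halting configuration. In an infinite chain
$u_0\vdash u_1\vdash\cdots$, the second case occurs infinitely often, at
intervals tending to infinity. So $M$ does not halt on $m$. Conversely, if $M$
does not halt on $m$, then there is such a chain with $|u_0|=\max(m,1)$.

\smallskip
\textbf{Step 2.} Add a padding symbol $\#$. For words with $|w'|=2|w|$, write
$w\Rightarrow w'$ if deleting the padding gives snapshots $u\vdash u'$, and the
padding in $w'$ is placed as follows: $w'_{2i-1}\ne\#$ iff $w_i\ne\#$, and
$w'_{2i}\ne\#$ iff $w_i$ is the last letter of $w$ other than $\#$. Any
infinite $\vdash$-chain can be padded to an infinite $\Rightarrow$-chain with
the same first word, and deleting the padding reverses this. We can construct a
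deterministic finite automaton which reads the triples
$(w_i,w'_{2i-1},w'_{2i})$ in order, and accepts iff $w\Rightarrow w'$.

\smallskip
\textbf{Step 3.} Identify $\{1,\ldots,K\}$ with the set of triples consisting
of a letter, a bit and a state of the automaton. Given $(k,l,m,r)$, let $q$ be
the state reached from the state of $l$ on reading the letters of $(k,l,m)$.
Put $(k,l,m,r)$ in $\Omega(M)$ iff:
\begin{itemize}
\item the bits of $l$ and $m$ both differ from the bit of $k$;
\item if $m$ and $r$ have the same bit, then the state of $r$ is $q$;
\item if $m$ and $r$ have different bits, then $q$ is accepting and the state
of $r$ is the initial state.
\end{itemize}

Suppose that $c$ obeys $\Omega(M)$ from $j_0$. Call a maximal interval of
indices on which the bit of $c_j$ is constant a \emph{row}. The bit is not
eventually constant, so there is a finite row $[a,b]$ with $a>j_0$. For any
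such row, the first condition shows that $[2a+1,2b+2]$ is also a row. The other
conditions, for $a-1\le j\le b$, show that the words $w$ and $w'$ spelt by
these two rows satisfy $w\Rightarrow w'$. By iteration we obtain an infinite
$\Rightarrow$-chain.

Conversely, let $w_0\Rightarrow w_1\Rightarrow\cdots$ be an infinite chain, and
let $a_i=|w_i|-1$, so that $a_{i+1}=2a_i+1$. Write $w_i$ on the interval
$[a_i,2a_i]$, with bit $i\bmod2$. For $j$ in this interval, let the state of
$c_{2j+1}$ be that of the automaton, running on $(w_i,w_{i+1})$, just before it
reads the letter of $c_j$. Complete the sequence arbitrarily. Then $c$ obeys
$\Omega(M)$ from $a_0$. This proves (i), and (ii) is the case $|w_0|=1$.
\end{proof}

\begin{thm}[Undecidability]\label{thm:main}
\mbox{}
\begin{enumerate}
\item[(i)] The set of identities $\varepsilon$ such that $\V(\varepsilon)$ is
locally finite is $\Pi^0_2$-complete.
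\item[(ii)] The set of identities $\varepsilon$ such that the free algebra of
$\V(\varepsilon)$ on $n$ generators is finite is $\Sigma^0_1$-complete for each
$n\ge2$, and is decidable for $n=1$.
\end{enumerate}
\end{thm}

\begin{proof}
The free algebra on $n$ generators is finite iff some finite set of terms,
containing the $n$ variables and the constants, is closed under the operations
up to equalities provable from $\varepsilon$. This condition is $\Sigma^0_1$,
uniformly in $n$ and $\varepsilon$. Hence local finiteness is $\Pi^0_2$.

By Theorem~\ref{thm:rep} and Proposition~\ref{prop:machine},
$\V(\varepsilon_{\Omega(M)})$ is locally finite iff $M$ halts on every input.
The latter property of $M$ is $\Pi^0_2$-complete, which proves (i).

Now consider only machines $M$ which begin by erasing their input. If $M$
halts, then $\V(\varepsilon_{\Omega(M)})$ is locally finite. If it does not,
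then this variety contains an infinite algebra with two generators, by
Proposition~\ref{prop:machine}(ii) and Theorem~\ref{thm:rep}(i). This reduces
the halting problem to the set in (ii) for each $n\ge2$.

The case $n=1$ is classical. By Example~\ref{ex:ladder}, the free algebra of
$\V(\varepsilon)$ on one generator is infinite iff $\Up(L)$ satisfies
$\varepsilon$. This is a monadic second-order statement about $(\N,<)$, and
such statements are decidable by B\"uchi's Theorem~\cite{Buchi}.
\end{proof}

The next Corollary strengthens the fact, proved in~\cite{HMMQ}, that local
finiteness cannot be tested on a fixed number of generators.

\begin{cor}
There is no computable function $n(\varepsilon)$ such that $\V(\varepsilon)$ is
locally finite whenever its free algebra on $n(\varepsilon)$ generators is
finite.
\end{cor}

\begin{proof}
Otherwise local finiteness would be a $\Sigma^0_1$ property.
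\end{proof}

\section{Two open subsets of the Cantor set}\label{sec:cantor}

We recall some definitions from~\cite{Apps}. Let $P$ be a poset, and let
$\{X_p\mid p\in P\}$ be a partition of a Stone space $W$ such that
$\overline{X_p}=\bigcup_{q\le p}X_q$ for all $p$. A compact open set $A$ is
\emph{trim of type $t(A)=p$} if the parts it meets are the $X_q$ with $q\ge p$.
The partition is a \emph{complete trim $P$-partition} if each point of each
$X_p$ has a trim neighbourhood of type $p$. \emph{Complete semi-trim}
partitions form a wider class, and we need only the following two of their
properties:
\begin{description}
\item[T1] the trim sets form a base for the topology;
\item[T2] if $A$ and $A'$ are trim and $t(A)\le t(A')$, then $A$ has a trim
subset of type $t(A')$.
\end{description}

Apps proved the following~\cite[Theorems 5.1 and 6.1]{Apps}.
\begin{itemize}
\item[(E)] If $P$ is a countable poset with a least element and no infinite
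ascending chain, then the Cantor set has a complete trim $P$-partition in which
no part has isolated points.
\end{itemize}
For a complete trim partition, the map $W\to P$ is continuous, open and
surjective when the upper sets of $P$ are taken as open. So
$U\mapsto\bigcup_{p\in U}X_p$ embeds $\Up(P)$ in the Heyting algebra of open
subsets of $W$.

\begin{thm}\label{thm:cantor}
There is no algorithm which decides, given an identity $\varepsilon$, whether
every pair of open subsets of the Cantor set that generates a Heyting algebra
satisfying $\varepsilon$ generates a finite closure algebra.
\end{thm}

\begin{proof}
Let $M$ be a machine which erases its input, and let
$\varepsilon=\varepsilon_{\Omega(M)}$. If $M$ halts, then $\V(\varepsilon)$ is
locally finite, and so all the closure algebras concerned are finite.

Otherwise some sequence $c$ obeys $\Omega(M)$ from $1$, and $B_0,B_1$ generate
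an infinite subalgebra of $\Up(F(c))$ satisfying $\varepsilon$. Let $P$ be
$F(c)$ with a least element adjoined. As each $C(y)$ is finite, every proper
upper subset of $F(c)$ is finite. Sending each of these to itself, and $F(c)$
to $P$, embeds $\Up(F(c))$ in $\Up(P)$. Now apply (E), and take the open sets
corresponding to $B_0$ and $B_1$.
\end{proof}

\begin{rem}
In this example the complements of the open sets generated have no isolated
points. Consider the systems $(R,J_1,J_2)$, with $R$ countable, such that
$J_1,J_2$ generate a Heyting algebra satisfying $\varepsilon$ and no $R/J$,
with $J$ in that algebra, has an atom. By the theorem of Macintyre and
Rosenstein, it is undecidable whether all these systems are
$\omega$-categorical.
\end{rem}

The partition determined by one open set always has a complete trim
refinement~\cite[\S7]{Apps}. The question at the end of that paper asks for a
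refinement such as a complete semi-trim partition when there are two or more
open subsets of the Cantor set. There need not be one.

\begin{thm}\label{thm:notrim}
There are open subsets $A_1$ and $A_2$ of the Cantor set $W$ such that no
complete semi-trim partition of $W$ has both $A_1$ and $A_2$ as unions of
parts.
\end{thm}

\begin{proof}
Apply (E) to the Rieger--Nishimura ladder with a least element adjoined. Write
$X_k$ for the part indexed by $p_k$, and let $A_1=X_0$. The open sets
$O_k=X_0\cup\cdots\cup X_k$ lie in the Heyting algebra generated by $A_1$.
Choose $z_k\in X_k$ for each $k$, and let $A_2$ be the complement of the
closure $Z$ of $\{z_k\mid k\ge0\}$. As $O_k$ is open, we have
$Z\cap X_k=\{z_k\}$. So for $k\ge1$ the set
\[
O_k\to(O_{k-1}\cup A_2)=W-\{z_k\}
\]
lies in the Heyting algebra generated by $A_1$ and $A_2$.

Suppose that $A_1$ and $A_2$ are unions of parts of some complete semi-trim
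partition; trim sets will now refer to this partition. Say that an open set $U$
is \emph{typed} if, whenever $A$ and $A'$ are trim with $A\subseteq U$ and
$t(A)\le t(A')$, we have $A'\subseteq U$. Open unions of parts are typed.

We claim that if $U$ and $V$ are typed, then any trim $A\subseteq U\cup V$ lies
in $U$ or in $V$. Choose a point of $A$ in the part indexed by $t(A)$, and
suppose that it lies in $U$. By T1 it has a trim neighbourhood inside
$A\cap U$, which must have type $t(A)$. Hence $A\subseteq U$, as claimed.

It follows that $U\cup V$ is typed, and clearly $U\cap V$ is typed. So is
$U\to V$. For let $A$ and $A'$ be trim, with $A\subseteq U\to V$ and
$t(A)\le t(A')$, and let $B'$ be any trim subset of $A'\cap U$. By T2, $A$ has
a trim subset $B$ of type $t(B')$. Then $B\subseteq U$, so $B\subseteq V$, and
therefore $B'\subseteq V$. By T1 we have $A'\cap U\subseteq V$.

Thus $W-\{z_k\}$ is typed for all $k\ge1$. By compactness, finitely many trim
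sets cover $W$, and one of them contains two points $z_k$ and $z_l$ with
$1\le k<l$. This set lies in the union of $W-\{z_k\}$ and $W-\{z_l\}$, but in
neither of them, contrary to the claim.
\end{proof}

The points $n_i$ with $j\le i<2j$ form an antichain in a linked ladder. So the
varieties used in this paper place no bound on the width of their posets, and
the method leaves the following open.

\begin{question}
For a fixed $w$, is local finiteness decidable for finitely based varieties of
Heyting algebras of width at most $w$? If not, what is the least $w$ for which
it is undecidable?
\end{question}

\end{document}
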